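# Nonuniqueness at all frequencies: the fractional Calderón problem and Gel'fand's problem for bounded measurable coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$ we construct two bounded measurable, uniformly elliptic matrices $A_\pm$, equal to $I$ outside a ball and not related by a change of variables, for which the operators $(-\nabla\cdot A_\pm\nabla)^s$ have the same exterior Dirichlet-to-Neumann map for every $s\in(0,1)$. The underlying local operators are conjugate by a unitary map that is the identity outside the ball. Uniqueness therefore also fails in Gel'fand's inverse boundary spectral problem, and we show that it fails there even for isotropic media. In the plane we prove the opposite: partial exterior data determine both a bounded measurable $A$ and a bounded potential, up to the natural gauge.

## 1. Introduction

A *medium* is a pair $(A,\rho)$, where $A$ is a measurable real symmetric matrix, $\rho$ is a measurable function, and $cI\le A\le CI$, $c\le\rho\le C$ for some $c,C>0$. For a bi-Lipschitz map $F$ put
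$$F_*A=\frac{DF\,A\,DF^T}{|\det DF|}\circ F^{-1}.$$
Let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain and $\Omega_e=\mathbb R^n\setminus\overline\Omega$.

**The fractional Calderón problem.** Let $L_A=-\nabla\cdot A\nabla$ on $L^2(\mathbb R^n)$ and $0<s<1$. By interpolation, $L_A^s$ has form domain $H^s(\mathbb R^n)$. Let $\widetilde H^s(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in this space. Let $q\in L^\infty(\Omega)$ be real. We always assume that $0$ is not a Dirichlet eigenvalue of $L_A^s+q$ in $\Omega$. Then for $f\in H^s(\mathbb R^n)$ the problem
$$(L_A^s+q)u=0\ \text{ in }\Omega,\qquad u-f\in\widetilde H^s(\Omega)$$
has a unique solution, and we set $\Lambda^s_{A,q}f=(L_A^su)|_{\Omega_e}$. The question is whether this map determines $A$ and $q$.

**Gel'fand's problem.** Let $\Lambda_{A,\rho}(\lambda)$ be the Dirichlet-to-Neumann (DN) map of $-\nabla\cdot A\nabla u=\lambda\rho u$ in $\Omega$. The question is whether these maps, for all $\lambda$, determine the medium.

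### Previous results

Ghosh, Salo and Uhlmann [GSU] determined $q$ when $A=I$. Ghosh, Lin and Xiao [GLX] did so for any known smooth $A$. The recovery of $A$ was reduced to the local Calderón problem in [GU, CGRU]. Smooth metrics were recovered on closed manifolds in [FGKU], and from exterior data in [FGKRSU]. Feizmohammadi, Krupchyk and Uhlmann [FKU] recover a smooth metric and potential together on closed manifolds, and announce a Euclidean version. For the fractional conductivity equation, which is a different model, uniqueness holds for $L^\infty$ conductivities [UZ].

Gel'fand's problem was solved for smooth coefficients by Belishev and Kurylev [Be, BK]. Extensions cover $C^2_*$ metrics [AKKLT] and certain spaces with Ricci curvature bounds [HL].

At zero frequency, recent preprints of OpenAI prove uniqueness for smooth metrics [O1] and nonuniqueness for bounded measurable scalar conductivities [O2]. The latter result concerns $n=3$ and $\lambda=0$. Other counterexamples use degenerate coefficients [GKLU], partial or disjoint data [DKN, Y], or a single frequency [DEHKN]. I know of no earlier counterexample with uniformly elliptic coefficients and full data at all frequencies.

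### New results

Fix an open ball $B$ with $\overline B\subset\Omega$. Call two media $(A_\pm,\rho_\pm)$ on $\mathbb R^n$ *indistinguishable* if both equal $(I,1)$ outside $B$ and there is a unitary map $U:L^2(\rho_+dx)\to L^2(\rho_-dx)$ that maps $H^1(\mathbb R^n)$ onto itself and satisfies
$$Uu=u\ \text{ outside }B,\qquad \int A_-\nabla Uu\cdot\nabla Uu=\int A_+\nabla u\cdot\nabla u .$$

**Theorem 1.** *Let $n\ge3$.*

*(a) There are indistinguishable isotropic media $(\gamma_\pm I,\rho_\pm)$ with $\gamma_+\ne\gamma_-$ and $\rho_+\ne\rho_-$ almost everywhere in a nonempty open set.*

*(b) There are indistinguishable media $(A_\pm,1)$ such that no bi-Lipschitz homeomorphism $F$ of $\Omega$ satisfies $F_*A_+=A_-$.*

**Corollary 2.** *For both pairs, the Dirichlet eigenvalues in $\Omega$ coincide, suitable orthonormal eigenbases coincide in $\Omega\setminus B$, and $\Lambda_{A_+,\rho_+}(\lambda)=\Lambda_{A_-,\rho_-}(\lambda)$ for every $\lambda\in\mathbb C$ outside the spectrum. For the pair in (b),*
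$$\Lambda^s_{A_+,0}=\Lambda^s_{A_-,0}\qquad\text{for every } s\in(0,1).$$

*Proof.* Since $U$ is unitary and changes nothing outside $B$, it fixes every function that vanishes on $B$. So it acts on $H^1(\Omega)$, where it preserves traces and the forms $\int_\Omega(A\nabla u\cdot\nabla\varphi-\lambda\rho u\varphi)$. This gives the first assertions.

In case (b) we have $UL_{A_+}=L_{A_-}U$, so $U$ also intertwines the forms of $L^s_{A_\pm}$ on $H^s$. For $u\in H^s$, the function $Uu-u$ is supported in $\overline B$ and hence lies in $\widetilde H^s(\Omega)$. Thus $U$ maps solutions to solutions with the same exterior values, and it fixes the test functions in $\Omega_e$. ∎

The same unitary map shows that wave, heat and Schrödinger experiments performed outside $B$ cannot separate the two media. The case $\lambda=0$ of (a) recovers the theorem of [O2] and extends it to all $n\ge3$.

The restriction on the dimension is sharp.

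**Theorem 3.** *Let $n=2$, let $\Omega_e$ be connected, and let $W_1,W_2\subset\Omega_e$ be nonempty open sets. Let $(A_j,1)$, $j=1,2$, be media with $A_j=I$ in $\Omega_e$, and let $q_j\in L^\infty(\Omega)$. Suppose that*
$$\Lambda^s_{A_1,q_1}f=\Lambda^s_{A_2,q_2}f\ \text{ in }W_2\qquad\text{for all }f\in C_c^\infty(W_1).$$
*Then there is an area-preserving bi-Lipschitz homeomorphism $F$ of $\mathbb R^2$, equal to the identity on $\Omega_e$, with $A_2=F_*A_1$ and $q_1=q_2\circ F$.*

The two media in Theorem 1(a) have the same wave speed, and the matrices in (b) are anisotropic. For $n\geq 3$ we do not settle the case of a scalar $A$ with $\rho=1$, the case of unweighted Laplace–Beltrami operators, or the recovery of $q$ for a known rough $A$.

### Method

We build a medium together with a Lipschitz map onto an infinite metric tree, so that averaging over the fibres commutes with the operator. The fibre over a branch point is the common boundary of many disjoint open sets (lakes of Wada). The fibres over the ends of the tree are single points, which form a Cantor set $K$.

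A reflection of the tree then gives a unitary symmetry of the operator. It reflects the fibre averages and fixes their orthogonal complement. We multiply the medium by $h^2$, where $h$ is harmonic off $K$, and compare the result with the one obtained from the reflected $h$.

Nested cells, a factor $h^2$ with source on the limit set, and a Baire argument producing scalar coefficients all appear in [O2]. That proof relies on the fact that constants are solutions, and on a cancellation arranged at zero frequency. The new ingredients here are the Wada junction, which decouples the operator itself, and the use of the reflection.

The reflection is in the spirit of Buser's transplantation [Bu]. Designing coefficients around a prescribed Green function follows David and Mayboroda [DaM]. For other lakes of Wada with controlled geometry, see [PW]. For the Laplacian, three domains cannot share a harmonic measure [Ts]; our junction does essentially this for a rough operator.

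## 2. Junctions

Until Section 7 we assume $n\ge3$. Choose an integer $a\ge3$ so large that $b:=a^{n-1}\le\lfloor (a-1)/2\rfloor^n$. Let $Q=[0,2a]^n$. Choose distinct cubes $Q_1,\dots,Q_b$ of the form $\prod_j[4m_j-2,4m_j]$, with integers $1\le m_j\le (a-1)/2$. They are disjoint and lie in the interior of $Q$. Put
$$X_0=\mathbb R^n\setminus\operatorname{int}Q,\qquad X_i=Q_i\quad(1\le i\le b),\qquad R=Q\setminus\bigcup_i\operatorname{int}Q_i .$$
We call the indices $0,\dots,b$ *colours*. Let $\nu_i$ be normalized surface measure on $\partial X_i$. We write $\nu(u)$ for $\int u\,d\nu$.

**Definition.** A *junction* is a medium $(A,\rho)$ on $R$ together with:

- disjoint open sets $O_i\supset X_i$ such that $Z=\mathbb R^n\setminus\bigcup O_i$ has measure zero;
- a Lipschitz function $t:\mathbb R^n\to[0,1]$ with $t=0$ on $Z$, $t=1$ on $\bigcup X_i$, and $0<t<1$ a.e. in $R$;
- a Borel function $w$ on $(0,1)$ with $\inf w>0$, and a probability measure $\mu$ on $Z$.

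With $D_i=O_i\setminus X_i$, we require
$$A\nabla t\cdot\nabla t=\rho\quad\text{a.e. in }R,\tag{J1}$$
$$\int_{D_i}\frac{A\nabla t\cdot\nabla u}{w(t)}\,dx=\nu_i(u)-\mu(u)\quad\text{for all Lipschitz }u\text{ and all }i.\tag{J2}$$

The essential point is that $\mu$ does not depend on $i$.

**Lemma 4.** *Given a junction and a Lipschitz function $u$, there are functions $\bar u_i$ on $[0,1]$ with $\operatorname{Lip}\bar u_i\le C\operatorname{Lip}u$, $\bar u_i(0)=\mu(u)$ and $\bar u_i(1)=\nu_i(u)$, such that for all bounded Borel $\phi$,*
$$\int_{D_i}\phi(t)\,u\rho\,dx=\int_0^1\phi\,\bar u_i\,w\,d\tau,\qquad \int_{D_i}\phi(t)\,A\nabla t\cdot\nabla u\,dx=\int_0^1\phi\,\bar u_i'\,w\,d\tau .$$

*Proof.* Put $J=A\nabla t/w(t)$ and
$$\bar u_i(\tau)=\mu(u)+\int_{D_i\cap\{t<\tau\}}J\cdot\nabla u\,dx.$$
The endpoint values follow from (J2). For continuous $\phi$, apply (J2) to the function $u\int_t^1\phi$. By (J1) and Fubini's theorem,
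$$\int_{D_i}\phi(t)\,u\,\frac{\rho}{w(t)}\,dx=\int_0^1\phi\,\bar u_i\,d\tau .$$
So $t$ pushes the measure $u\rho\,w(t)^{-1}dx$ forward to $\bar u_i\,d\tau$. In particular it pushes $\rho\,w(t)^{-1}dx$ forward to $d\tau$.

Since $|J\cdot\nabla u|\le C\operatorname{Lip}(u)\,\rho/w(t)$, it follows that $\bar u_i$ is Lipschitz and that $t$ pushes $J\cdot\nabla u\,dx$ forward to $\bar u_i'\,d\tau$. Multiply these measures by $w$. ∎

## 3. Construction of a junction

**Proposition 5.** *For every constant $\mathfrak d>0$ there is a junction with $\rho=1$ and $\det A=\mathfrak d$. The objects $O_i,t,w,\mu$ and the field $v=A\nabla t$ do not depend on $\mathfrak d$.*

In this section, boxes are closed and parallel to the axes. The distance $d$ and all neighbourhoods refer to the maximum norm. PL means piecewise linear.

### 3.1. Two PL lemmas

Let $\Box=[0,1]^n$. Call $Y\subset\Box$ *regular* if it is a finite union of boxes such that, in each coordinate, no number in $(0,1)$ is both a left endpoint of one box and a right endpoint of another. Write $\operatorname{fr}Y$ for the boundary of $Y$ relative to $\Box$.

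**Lemma 6.** *Let $M$ be even, let $Y$ be regular with all corners in $\frac2M\mathbb Z^n$, and let $0<\tau_0<1/M$. Then $P=\operatorname{fr}Y$ is a PL manifold with $\partial P=P\cap\partial\Box$. The closure of $\{x\in\Box:0<d(x,Y)\le\tau_0\}$ is PL homeomorphic to $P\times[0,\tau_0]$. The homeomorphism is the identity on $P$, has $d(\cdot,Y)$ as its second coordinate, and sends the part in $\partial\Box$ to $\partial P\times[0,\tau_0]$.*

*Proof.* Near any point, the indicator function of $Y$ is monotone in each coordinate, and it is independent of the coordinates normal to $\partial\Box$ at that point. So $P$ is locally a PL graph.

Cut $\Box$ along all endpoints of the boxes. Move the interior right endpoints by $+\tau$ and the interior left endpoints by $-\tau$. For $\tau\le\tau_0$ their order is unchanged. Hence the $\tau$-neighbourhood of $Y$ in $\Box$ is a fixed subcomplex of this moving grid.

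Each face of $P$ sweeps out a convex polytope. This polytope is combinatorially the product of the face with an interval, and $\tau$ is affine on it. Barycentric subdivision, using averages of vertices, gives the homeomorphism. ∎

The next lemma is a PL form of Moser's theorem.

**Lemma 7.** *Let $P$ be a compact connected PL manifold of dimension $m\ge1$. Let $\nu,\nu'$ be probability measures on $P$ with positive piecewise constant densities. There is a PL homeomorphism of $P$ that fixes $\partial P$ pointwise and pushes $\nu$ to $\nu'$. It extends from $P\times\{1\}$ to a PL homeomorphism of $P\times[0,1]$ that fixes $P\times\{0\}$ and $\partial P\times[0,1]$ pointwise.*

*Proof.* Triangulate $P$ so that both measures are uniform on each $m$-simplex. Identify two adjacent simplices, affinely on each, with a bipyramid whose apices are $\pm e_m$ and whose base is centred at $0$ in $\{x_m=0\}$.

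For $|c|<1$ let $\phi_c$ be the cone map that fixes the boundary of the bipyramid and sends $0$ to $ce_m$. Its Jacobian is $1-c$ on the upper simplex and $1+c$ on the lower one. The maps $\phi_{c'}^{-1}\phi_c$ therefore redistribute the mass of the two simplices in any positive proportion, keeping it uniform on each.

The adjacency graph of the simplices is connected, so finitely many such moves turn $\nu$ into $\nu'$. Each move extends to the product of the bipyramid with $[0,1]$: take the identity on the bottom and sides, and cone from an interior point. ∎

### 3.2. Patterns in a cube

Fix disjoint boxes $V_0,\dots,V_b\subset(\frac14,\frac34)^n$ with rational corners and equal volume $\kappa$. Put
$$\varepsilon=\frac{\kappa}{4n},\qquad \theta=1-(b+1)\kappa>\tfrac12 .$$
On each facet of $\Box$ fix $b+1$ distinct rational points, one for each colour, whose tangential coordinates lie in $(\frac14,\frac34)$. Call them *ports*.

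A *configuration* consists of:

- a set $\Phi$ that is either empty or a union of proper faces of $\Box$ containing $0$, with a colour assigned to it if it is nonempty;
- a selection of ports, none of which lies in $\Phi$.

There are finitely many configurations. For each one we construct sets $Y_0,\dots,Y_b\subset\Box$.

The *coat* is the $\varepsilon$-neighbourhood of $\Phi$ in $\Box$. Its volume is at most $\kappa/4$, and it misses the boxes $V_i$ and the selected ports.

Join the bottom facet of $V_i$ by an arc to each selected port of colour $i$. If $\Phi$ has colour $i$, also join that facet by one arc to a flat part of the frontier of the coat. Choose the arcs to be disjoint, simple, polygonal and parallel to the axes, with rational corners. They meet the facets at their ends perpendicularly, at interior points, and otherwise lie in
$$\operatorname{int}\Box\setminus\Big(\text{coat}\cup\bigcup_jV_j\Big).$$
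Such arcs exist because this open set is connected and, **as $n\ge3$**, stays connected when finitely many polygonal arcs are removed.

Thicken the arcs to *pipes* by taking their $\delta$-neighbourhoods in $\Box$, with $\delta$ small and rational. Let $Y_i$ be the union of $V_i$, its pipes, and the coat if $\Phi$ has colour $i$. Finally, lower the top facet of $V_i$ until $|Y_i|=\kappa$. This removes less than half of $V_i$, and the new height is rational. Call the shortened box the *hub*.

For small $\delta$ the following properties hold.

**(P1)** *The $Y_i$ are disjoint, connected and regular, and have volume $\kappa$.* Only regularity needs comment. The pipes contribute left endpoints of the form $c-\delta$ and right endpoints of the form $c+\delta$, with constants $c$ independent of $\delta$. The top of the hub has the form $c-O(\delta^2)$. So no coincidence occurs for small $\delta>0$.

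**(P2)** *The set $\operatorname{int}\Box\setminus\bigcup Y_i$ is connected.* The side of each pipe is homeomorphic to $S^{n-2}\times[0,1]$, which is connected, so paths can be diverted around the pipes.

**(P3)** *Each $\operatorname{fr}Y_i$ is nonempty and connected.* By (P1) and (P2), the sets $Y_i$ and $\overline{\Box\setminus Y_i}$ are connected polyhedra whose union is the simply connected cube. Their intersection is therefore connected.

Fix an even integer $M$ such that all corners in all these patterns lie in $\frac2M\mathbb Z^n$.

### 3.3. The lakes

Put $\ell_k=M^{-k}$, and call the closed cubes of the grid $\ell_k\mathbb Z^n$ the *$k$-cubes*. We construct increasing sets $X_i^k$, starting from $X_i^0=X_i$.

A $k$-cube is *free* if it is contained in no $X_i^k$. The only *cell* of level $0$ is $R$. The cells of level $k\ge1$ are the free $(k-1)$-cubes. The *children* of a cell of level $k$ are the free $k$-cubes in it.

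We maintain three properties, all true for $k=0$:

1. The $X_i^k$ are disjoint unions of closed cubes of the grid $2\ell_k\mathbb Z^n$.
2. The children of each cell are connected through common facets.
3. In each cell, every $X_i^k$ meets some child.

For each cell and each colour $i$, choose a spanning forest of the adjacency graph of the children, such that each tree contains exactly one child meeting $X_i^k$. Properties 2 and 3 make this possible.

Identify each child $E'$ with $\Box$ by the folding map
$$x\mapsto\big(\ell_k^{-1}\operatorname{dist}(x_j,2\ell_k\mathbb Z)\big)_{j=1}^n .$$
These identifications agree on common facets, so the ports match. By property 1, $E'\cap X_i^k$ corresponds to a union of proper faces containing $0$. In particular it is nonempty for at most one colour. Take this set as $\Phi$. Select the port of colour $i$ on a facet exactly when that facet corresponds to an edge of the $i$-th forest.

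Insert the resulting pattern in $E'$. Let $X_i^{k+1}$ be the union of $X_i^k$ and all the inserted sets $Y_i$.

The coats of colour $i$, together with $X_i^k$, form exactly the $\varepsilon\ell_k$-neighbourhood of $X_i^k$. The pipes join up across the selected ports. Hence $X_i^{k+1}\cap E'$ is exactly the copy of $Y_i$, and $\partial X_i^{k+1}$ crosses the facets of $E'$ perpendicularly. Properties 1–3 at level $k+1$ follow from (P1)–(P3).

Since $X_i^k\subset\operatorname{int}X_i^{k+1}$, the sets $O_i=\bigcup_kX_i^k$ are open. They are also disjoint. Every cell of positive level has exactly $\theta M^n$ children, so the free $k$-cubes have total volume $\theta^k|R|$. Their unions decrease to $Z=\mathbb R^n\setminus\bigcup O_i$. Thus $|Z|=0$.

### 3.4. Product structure

Let $E$ be a cell of level $k$ and $i$ a colour. Define the *patch* and the *block*
$$P=P_i(E)=\partial X_i^k\cap E,\qquad N=N_i(E)=\overline{(X_i^{k+1}\setminus X_i^k)\cap E}.$$
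For $k\geq1$ the patch is a copy of some $\operatorname{fr}Y_i$, and for $k=0$ it is $\partial X_i$. In both cases it is a connected PL manifold. Let $\nu_{i,E}$ be its normalized surface measure.

The *top* of the block is the union of the patches $P_i(E')$ over the children $E'$ of $E$. These patches overlap only in sets of surface measure zero.

**Lemma 8.** *There is a PL homeomorphism $\Psi:P\times[0,1]\to N$ with the following properties.*

*(i) $\Psi(\xi,0)=\xi$, and $d(\Psi(\xi,y),X_i^k)=\varepsilon\ell_ky$ for $\xi\in\partial P$. If $k\ge1$, then $\Psi(\partial P\times[0,1])=N\cap\partial E$.*

*(ii) $\Psi(\cdot,1)$ maps $P$ onto the top, and pushes $\nu_{i,E}$ to the average of the $\nu_{i,E'}$ over the children.*

*(iii) $\Psi$ pushes $\nu_{i,E}\otimes dy$ to normalized Lebesgue measure on $N$.*

*Proof.* The coats in $N$ form a collar of $P$ of width $\varepsilon\ell_k$. For $k\ge1$, Lemma 6 gives it a product structure satisfying (i). For $k=0$ the collar is the region between two concentric cubes.

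The rest of $N$ consists of hubs and pipes, which avoid $P$ and $\partial E$. Truncate the pipes where they enter a hub or the collar, and attach the pieces one at a time, moving outwards along the forest. Each tree is joined to the collar by exactly one pipe. So each new piece is a PL $n$-ball that meets the preceding union in a single $(n-1)$-cube lying in both boundaries.

Such an attachment changes a PL manifold only by a PL homeomorphism that is the identity outside an arbitrarily small neighbourhood of the ball [RS, Lemma 3.25]. We obtain a PL homeomorphism $P\times[0,1]\to N$ that satisfies (i) and sends $P\times\{1\}$ to the top.

Apply Lemma 7 to $P$ to arrange (ii). Then apply it to $P\times[0,1]$, keeping the whole boundary fixed, to arrange (iii). ∎

Up to translation and dilation, there are only finitely many blocks with their marked patches, since for $k\ge1$ all these sets are subcomplexes of a cube divided into $M^{2n}$ parts. Choose one $\Psi$ for each type and use scaled copies of it.

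### 3.5. Proof of Proposition 5

Put $g_k=\ell_k-\ell_{k+1}$. On a block of level $k$ define
$$t(\Psi(\xi,y))=\ell_k-g_ky,\qquad v(\Psi(\xi,y))=-g_k^{-1}\partial_y\Psi(\xi,y).$$
Then $v\cdot\nabla t=1$. The pair $(\nabla t,v)$ is constant on each simplex of a triangulation of the block. By scaling, it takes **only finitely many values over all blocks**.

Set $t=1$ on $\bigcup X_i$ and $t=0$ on $Z$. By (i), the definitions of $t$ agree on adjacent blocks of the same level. Blocks of levels $k$ and $k+1$ meet in $\partial X_i^{k+1}$, where both definitions give $\ell_{k+1}$. Also $t(x)\to0$ as $x$ approaches $Z$, because $x$ then leaves each closed set $X_i^k$. So $t$ is continuous, and it is locally Lipschitz with a uniform constant wherever it is nonzero. Hence it is Lipschitz.

Define $w=\kappa\theta^k|R|/g_k$ on $(\ell_{k+1},\ell_k]$. Since $\theta M\ge1$, we have $\inf w>0$.

Let $m_k$ be the number of cells of level $k$. By (P1), every block of level $k$ has volume $\kappa\theta^k|R|/m_k$. By (iii),
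$$\int_{N_i(E)}\frac{v\cdot\nabla u}{w(t)}\,dx=\frac1{m_k}\int_P\big(u(\xi)-u(\Psi(\xi,1))\big)\,d\nu_{i,E}(\xi).$$
Put $\nu_i^k=m_k^{-1}\sum_E\nu_{i,E}$, so that $\nu_i^0=\nu_i$. By (ii), the sum of these integrals over the cells of level $k$ is $\nu_i^k(u)-\nu_i^{k+1}(u)$.

For every colour $j$ and every $l\ge k$, the measure $\nu_j^l$ is an average of $m_k$ probability measures, one supported in each cell of level $k$. Therefore
$$|\nu_j^l(u)-\nu_i^k(u)|\le C\ell_k\operatorname{Lip}u .$$
So all the sequences $(\nu_i^k)_k$ converge weakly to the same probability measure $\mu$ on $Z$. Summing over $k$ gives (J2), with $v$ in place of $A\nabla t$.

Finally, set
$$A=v\otimes v+\big(\mathfrak d\,|\nabla t|^2\big)^{1/(n-1)}\Big(I-\frac{\nabla t\otimes\nabla t}{|\nabla t|^2}\Big).$$
This matrix is positive definite and takes finitely many values. It satisfies $A\nabla t=v$ and $\det A=\mathfrak d$. Thus (J1) and (J2) hold with $\rho=1$. ∎

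## 4. An isotropic junction

We use the Baire category method for differential inclusions [Ki]; compare [O2, §3]. Here we also need upper and lower bounds on the gradient, because it determines $\rho$.

**Lemma 9.** *Let $p_0,v_0\in\mathbb R^n$ with $p_0\cdot v_0>0$. There is a constant $C$ with the following property. Let $O$ be a bounded open set and $\eta$ a positive continuous function on $O$. Then there are a Lipschitz function $\varphi$ and a bounded field $j$, both vanishing outside $O$, such that $\operatorname{div}j=0$ in $\mathbb R^n$, $|\varphi|\le\eta$ in $O$, and a.e. in $O$*
$$v_0+j=\gamma\,(p_0+\nabla\varphi),\qquad C^{-1}\le\gamma\le C,\qquad C^{-1}\le|p_0+\nabla\varphi|\le C.$$

*Proof.* We may assume that $p_0$ and $v_0$ are not parallel. For large $\Lambda$, let $\mathcal U$ be the set of pairs $(p,v)=(e+\beta f,\ \alpha e+f)$ with
$$e\perp f,\quad \Lambda^{-1}<|e|,|f|<\Lambda,\quad \alpha,\beta>0,\quad\alpha+\beta<\Lambda,\quad\alpha\beta>1 .$$
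Define the compact set $\mathcal K$ in the same way, but with $\alpha\beta=1$ and with non-strict bounds involving $\Lambda$. On $\mathcal K$ we have $v=\alpha p$, $\Lambda^{-1}\le\alpha\le\Lambda$ and $|p|\ge\Lambda^{-1}$. So it suffices to obtain values in $\mathcal K$.

*The set $\mathcal U$ is open and contains $(p_0,v_0)$.* Given $\alpha,\beta$, we recover
$$e=\frac{\beta v-p}{\alpha\beta-1},\qquad f=\frac{\alpha p-v}{\alpha\beta-1}.$$
Orthogonality becomes the equation $(\beta v-p)\cdot(\alpha p-v)=0$. Its $\alpha$-derivative is $(\alpha\beta-1)|e|^2\ne0$, so $\mathcal U$ is open. For $(p_0,v_0)$, choose $\beta$ with $\beta\,p_0\cdot v_0>|p_0|^2$ and solve the equation for $\alpha$. This gives
$$\alpha\beta-1=\frac{|\beta v_0-p_0|^2}{\beta\, p_0\cdot v_0-|p_0|^2}>0$$
and $e,f\neq0$. Hence $(p_0,v_0)\in\mathcal U$ for large $\Lambda$.

*Oscillations.* Replacing $(\alpha,\beta)$ by $(\alpha+r,\beta-r)$ moves a point $z\in\mathcal U$ to $z+r(-f,e)$. In either direction, this line stays in $\mathcal U$ until it reaches $\mathcal K$. For a cutoff $\chi$ put
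$$\varphi_k=-k^{-1}r\chi\sin(kf\cdot x),\qquad j_k=|f|^{-2}\big((e\cdot\nabla\varphi_k)f-(f\cdot\nabla\varphi_k)e\big).$$
Then $\operatorname{div}j_k=0$, and
$$(\nabla\varphi_k,j_k)=r\chi\cos(kf\cdot x)\,(-f,e)+O(1/k).$$

Let $\mathcal X_0$ be the set of $\mathcal U$-valued maps $z=(p_0+\nabla\varphi,v_0+j)$ with $\varphi,j\in C_c^\infty(O)$, $\operatorname{div}j=0$ and $|\varphi|<\eta$. Given $z\in\mathcal X_0$, cover most of $O$ by finitely many disjoint small balls on which $z$ is nearly constant. In each ball add the oscillation above, with amplitude $\frac12\operatorname{dist}(z,\mathcal K)$ evaluated at the centre. For large $k$ this gives $z^{(k)}\in\mathcal X_0$ with $z^{(k)}\rightharpoonup z$ and
$$\liminf_k\|z^{(k)}-z\|_{L^2}^2\ge c\int_O\operatorname{dist}(z,\mathcal K)^2,\tag{1}$$
where $c>0$ is independent of $z$.

*Conclusion.* The weak $L^2$ closure $\mathcal X$ of $\mathcal X_0$ is compact and metrizable. The $L^2$ norm is lower semicontinuous on $\mathcal X$, so by Baire's theorem it has a point of continuity $z$. Every sequence in $\mathcal X$ converging weakly to $z$ then converges strongly. Take $z_m\in\mathcal X_0$ converging to $z$, apply (1) to each $z_m$, and pass to a diagonal sequence. This gives $\int_O\operatorname{dist}(z,\mathcal K)^2=0$. The remaining properties pass to weak limits. ∎

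**Proposition 10.** *There is a junction with $A=\gamma I$.*

*Proof.* Start from the junction of Section 3.5. Apply Lemma 9 with $(p_0,v_0)=(\nabla t,v)$ in each open simplex of each block. At level $k$, take $\eta=\frac12\operatorname{dist}(t,\{\ell_{k+1},\ell_k\})$. Only finitely many pairs $(p_0,v_0)$ occur, so the constants are uniform.

We obtain a Lipschitz function $\tilde t=t+\sum\varphi$ and a field $\tilde v=v+\sum j=\gamma\nabla\tilde t$. On each simplex, $w(\tilde t)=w(t)$ is constant and $\int j\cdot\nabla u=0$. Hence (J2) persists. Define $\rho=\gamma|\nabla\tilde t|^2$. It is bounded above and below by positive constants, and (J1) holds. ∎

## 5. The tree and its hidden symmetry

Let $S_i(x)=x/a+c_i$ map $Q$ onto $Q_i$. For a finite word $\alpha=\alpha_1\dots\alpha_k$ in the letters $1,\dots,b$, put $S_\alpha=S_{\alpha_1}\circ\dots\circ S_{\alpha_k}$ and $Q_\alpha=S_\alpha Q$. The sets $S_\alpha R$ tile $Q\setminus K$, where
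$$K=\bigcap_k\bigcup_{|\alpha|=k}Q_\alpha$$
is a Cantor set of measure zero.

Throughout this section, $(A,\rho)$ is a medium on $Q$ such that every $(A,\rho)\circ S_\alpha$ is a junction on $R$, with the same $O_i,t,w,\mu$.

### The tree

For each word $\alpha$, take a star with legs $(\alpha,0),\dots,(\alpha,b)$ of length $a^{-|\alpha|}$. Let $\tau$ denote distance from its centre. For $i\ge1$, glue the tip of $(\alpha,i)$ to the tip of $(\alpha i,0)$, and call this point $p_{\alpha i}$. The root is the tip of $(\emptyset,0)$.

Let $T$ be the metric completion of this tree. The added points, which we call ends, form a set $\partial T$. Define a measure $m$ on $T$ by
$$dm=b^{-|\alpha|}\,w(a^{|\alpha|}\tau)\,d\tau\quad\text{on each leg }(\alpha,i).$$

Define $\pi:Q\to T$ as follows. For $x\in R\cap O_i$, send $S_\alpha x$ to the point of the leg $(\alpha,i)$ with $\tau=a^{-|\alpha|}t(x)$. Send $S_\alpha Z$ to the centre of the star, and send each point of $K$ to the corresponding end.

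The map $\pi$ is Lipschitz. Indeed, a segment joining two different sets $O_i$ meets $Z$, so $\pi$ has Lipschitz constant at most $\operatorname{Lip}t$ on each $S_\alpha R$. The truncations of $\pi$ that equal $p_\beta$ on $Q_\beta$ for $|\beta|=k$ obey the same bound on $Q$, and they converge uniformly to $\pi$.

### Averages

Let $u$ be Lipschitz on $Q$. Apply Lemma 4 to each $u\circ S_\alpha$ and rescale. This defines a function $\bar u$ on each leg.

The definitions agree at each centre, because $\mu$ does not depend on the colour. They agree at $p_\beta$, where both give the mean of $u$ over $\partial Q_\beta$. So $\bar u$ extends to a Lipschitz function on $T$. Since the cubes $Q_\beta$ shrink to points,
$$\bar u\circ\pi=u\quad\text{on }K.\tag{2}$$
Using $b=a^{n-1}$, Lemma 4 gives, for bounded Borel $\phi$ and Lipschitz $f$ on $T$,
$$\int_Q(\phi\circ\pi)\,u\rho\,dx=\int_T\phi\,\bar u\,dm,\tag{3}$$
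$$\int_Q(\phi\circ\pi)\,A\nabla(f\circ\pi)\cdot\nabla u\,dx=\int_T\phi\,f'\,\bar u'\,dm.\tag{4}$$
The chain rule used in (4) is valid because, by (3), preimages of $m$-null sets are null. We also have $\bar1=1$ and, by (3), $\overline{(f\circ\pi)u}=f\bar u$.

### An odd harmonic function

For $i=1,2$, let $T_i$ consist of the leg $(\emptyset,i)$ and everything beyond it. Let $\sigma$ be the isometry of $T$ that swaps $T_1$ and $T_2$, by exchanging the first letters $1$ and $2$, and fixes the rest. It preserves $m$.

Define a continuous function $G$ on $T$ as follows. Set $G=0$ outside $T_1\cup T_2$. On a leg of $T_1$ with tip $p_\beta$, prescribe the derivative in the direction away from the root by
$$G'\,\frac{dm}{d\tau}=b^{1-|\beta|}.$$
On $T_2$ set $G=-G\circ\sigma$. Since $|G'|\le b/\inf w$, the function $G$ is Lipschitz. It is positive on $\pi(Q_1)$.

The current $G'\,dm/d\tau$ is conserved at every vertex. At the first centre, the currents $+1$ and $-1$ cancel. Hence, for Lipschitz $f$,
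$$\int_TG'f'\,dm=\lim_{k\to\infty}b^{1-k}\sum_{|\beta|=k,\ \beta_1=1}\big(f(p_\beta)-f(\sigma p_\beta)\big).$$
The limit is zero if $f=0$ on $\partial T$. By (2) and (4),
$$\int_QA\nabla(G\circ\pi)\cdot\nabla u\,dx=0\quad\text{for every Lipschitz }u\text{ with }u|_K=0.\tag{5}$$

### Transplantation

Fix $\eta>0$ with $\eta\|G\|_\infty<\frac12$. Put $H_\pm=1\pm\eta G$ and $h_\pm=H_\pm\circ\pi$. Note that $H_-=H_+\circ\sigma$.

**Proposition 11.** *There is a linear bijection $U$ of $\operatorname{Lip}(Q)$ such that $Uu=u$ near $\partial Q$ and*
$$\int_Qh_-^2\,(Uu)^2\rho=\int_Qh_+^2\,u^2\rho,\qquad\int_Qh_-^2\,A\nabla Uu\cdot\nabla Uu=\int_Qh_+^2\,A\nabla u\cdot\nabla u .$$

*Proof.* Every Lipschitz $u$ has a unique decomposition $u=f\circ\pi+z$ with $f,z$ Lipschitz and $\bar z=0$, namely $f=\bar u$. By (2), $z=0$ on $K$. Define
$$Uu=f\circ\sigma\circ\pi+\frac{h_+}{h_-}\,z .$$
The second term again has average zero. So $U$ is bijective, and its inverse is obtained by exchanging $h_+$ and $h_-$. On $O_0\cap Q$ the map $\pi$ takes values in the root leg, so $Uu=u$ there.

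Let $(h,H)$ be either $(h_+,H_+)$ or $(h_-,H_-)$. Pointwise,
$$A\nabla(hz)\cdot\nabla(hz)=h^2A\nabla z\cdot\nabla z+A\nabla h\cdot\nabla(hz^2).$$
The last term integrates to zero by (5). The cross terms between $f\circ\pi$ and $z$ vanish by (3) and (4), since $\bar z=0$. Therefore
$$\int_Qh^2u^2\rho=\int_TH^2f^2\,dm+\int_Q(hz)^2\rho,$$
$$\int_Qh^2A\nabla u\cdot\nabla u=\int_TH^2(f')^2\,dm+\int_QA\nabla(hz)\cdot\nabla(hz).$$
Passing from $(h_+,u)$ to $(h_-,Uu)$ composes both $H$ and $f$ with $\sigma$, and leaves the product $hz$ unchanged. So both right-hand sides are unchanged. ∎

## 6. Proof of Theorem 1

After a dilation and a translation, we may assume $Q\subset B$. Outside $Q$ set $A=I$, $\rho=1$, $h_\pm=1$ and $Uu=u$. Compactly supported Lipschitz functions are dense in $L^2$ and in $H^1$. So Proposition 11 shows that the media $(h_\pm^2A,h_\pm^2\rho)$ are indistinguishable. The map $U$ remains unitary if both densities are modified in the same way outside $Q$.

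**(a)** Use the junction of Proposition 10 in every $S_\alpha R$. Then both media are isotropic, and $h_+>h_-$ on $Q_1$.

**(b)** Use the junctions of Proposition 5, with $\mathfrak d=2^{n-2}$ inside $Q_1$ and $\mathfrak d=1$ elsewhere. Thus $\rho=1$. By (3) and the oddness of $G$,
$$\int_Qh_\pm^2=|Q|+\eta^2\int_TG^2\,dm.$$
Choose $\zeta\in C_c^\infty(B\setminus Q)$ with $\int\zeta=\int_TG^2\,dm$. For small $\eta$, the functions $r_\pm=h_\pm^2-\eta^2\zeta$ are positive and Lipschitz, and $\int_Br_\pm=|B|$. The media $(h_\pm^2A,r_\pm)$ are indistinguishable.

By the Dacorogna–Moser theorem [DM], a positive Hölder function on $\overline B$ with mean one is the Jacobian of a $C^1$ diffeomorphism of $\overline B$ that fixes $\partial B$ pointwise. Let $F_\pm$ be such maps for $r_\pm$, extended by the identity, and set
$$A_\pm=(F_\pm)_*(h_\pm^2A).$$
The map $u\mapsto\big(U(u\circ F_+)\big)\circ F_-^{-1}$ shows that the media $(A_\pm,1)$ are indistinguishable.

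It remains to exclude a change of variables. The quantity
$$\mathcal V(A)=\int_\Omega(\det A)^{1/(n-2)}\,dx$$
is invariant under push-forward by bi-Lipschitz homeomorphisms of $\Omega$, because $(\det F_*A)\circ F=|\det DF|^{2-n}\det A$. Put $p=2n/(n-2)$. By (3) and the symmetry $\sigma$, we have $\int_Qh_+^p=\int_Qh_-^p$. Hence
$$\mathcal V(A_+)-\mathcal V(A_-)=\int_Q(h_+^p-h_-^p)(1+\mathbf 1_{Q_1})=\int_{Q_1}(h_+^p-h_-^p)>0.\qquad∎$$

## 7. The plane: proof of Theorem 3

Write $L_j=L_{A_j}$. We use two known theorems on bounded measurable, symmetric, uniformly elliptic matrices in the plane.

- **[ALP]** If two such matrices on a disc have the same zero-frequency DN map, then one is the push-forward of the other by a quasiconformal homeomorphism that fixes the boundary pointwise.
- **[Al]** A solution of $L_Au=\lambda u$ in $\mathbb R^2$ that vanishes on a nonempty open set vanishes identically.

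The next lemma is a variant of the moment argument of [FGKU]. The idea of applying such a lemma twice to remove the potential appears, for smooth closed manifolds, in [FKU].

**Lemma 12.** *Let $W\subset\Omega_e$ be open, and let $u_1,u_2\in H^s$ agree in $W$. Put $g=L_1^su_1-L_2^su_2$. Suppose that for each $\varphi\in C_c^\infty(W)$ there is $C$ such that $|\langle g,\Delta^k\varphi\rangle|\le C^{k+1}$ for all $k\geq0$. Then $g=0$ in $W$, and $\chi(L_1)u_1=\chi(L_2)u_2$ in $W$ for all bounded Borel $\chi$.*

*Proof.* Fix $\varphi$. Define a signed measure $\beta$ on $[0,\infty)$ by
$$\int\chi(\omega^2)\,d\beta(\omega)=\langle u_1,\chi(L_1)\varphi\rangle-\langle u_2,\chi(L_2)\varphi\rangle.$$
All its absolute moments are finite, since $L_j^k\varphi=(-\Delta)^k\varphi$. So $c(y)=\int\cos(y\omega)\,d\beta$ is smooth, with bounded derivatives.

For small $|y|$, the free wave with data $(\varphi,0)$ is supported in $W$. It therefore equals $\cos(y\sqrt{L_j})\varphi$ for both $j$. Hence $c=0$ on some interval $[-\delta,\delta]$.

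Use the identity $\omega^{2s}=C_s\int_0^\infty(1-\cos y\omega)\,y^{-1-2s}dy$ and integrate by parts $2k$ times. This gives
$$|\langle g,\Delta^k\varphi\rangle|=\Big|\int\omega^{2s+2k}d\beta\Big|=C_s\frac{\Gamma(1+2s+2k)}{\Gamma(1+2s)}\,|a_k|,\qquad a_k=\int_\delta^\infty\frac{c(y)\,dy}{y^{1+2s+2k}}.$$
Thus $|a_k|^{1/k}\to0$.

In the variable $y^{-2}$, the $a_k$ are the moments of a finite measure on $(0,\delta^{-2}]$. Its Cauchy transform $\sum a_kz^{-k-1}$ extends holomorphically to $\mathbb C\setminus\{0\}$, so the measure vanishes by Stieltjes inversion. Hence $c=0$, and so $\beta=0$. ∎

**Step 1: removing the potentials.** Let $f\in C_c^\infty(W_1)$, and let $u_j$ be the corresponding solutions. Let $\varphi\in C_c^\infty(W_2)$, let $\chi$ be a bounded real Borel function with compact support, and put $w_j=\chi(L_j)\varphi$. Lemma 12 in $W_2$ gives $\langle u_1,w_1\rangle=\langle u_2,w_2\rangle$.

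Let $\psi_j\in\widetilde H^s(\Omega)$ solve $(L_j^s+q_j)\psi_j=w_j$ in $\Omega$. Test this equation with $u_j-f$, and test the equation for $u_j$ with $\psi_j$. We get
$$\langle u_j-f,w_j\rangle=-\langle f,L_j^s\psi_j\rangle.\tag{6}$$
Since $f$ is arbitrary, it follows that
$$w_1-w_2=L_1^s\psi_1-L_2^s\psi_2\quad\text{in }W_1.$$
The norms $\|L_j^kw_j\|$ grow at most exponentially in $k$, and $\psi_1=\psi_2=0$ in $W_1$. So Lemma 12 applies to $\psi_1,\psi_2$ and gives $w_1=w_2$ in $W_1$.

Passing to limits in $\chi$, we find that $D_\lambda=(L_1+\lambda)^{-1}-(L_2+\lambda)^{-1}$ satisfies $\langle D_\lambda\varphi,f\rangle=0$ for all $\lambda>0$. Every function in the range of $D_\lambda$ solves $(-\Delta+\lambda)u=0$ in the connected set $\Omega_e$, and so is analytic there. By analytic continuation and the symmetry of $D_\lambda$,
$$D_\lambda\varphi=0\ \text{ in }\Omega_e\qquad\text{for all }\varphi\in C_c^\infty(\Omega_e).$$

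Take a disc $\mathbb D\supset\overline\Omega$, and $\zeta\in C_c^\infty(\mathbb D)$ equal to one near $\overline\Omega$. Suppose $u\in H^1(\mathbb D)$ solves $(L_1+\lambda)u=0$. Then $\varphi=(L_1+\lambda)(\zeta u)$ lies in $C_c^\infty(\Omega_e)$. The function $(L_2+\lambda)^{-1}\varphi+(1-\zeta)u$ solves the equation for $L_2+\lambda$ in $\mathbb D$, and equals $u$ outside $\overline\Omega$.

So the DN maps of $L_1+\lambda$ and $L_2+\lambda$ on $\mathbb D$ agree for all $\lambda>0$. By continuity they also agree for $\lambda=0$.

**Step 2: recovering $A$.** By [ALP], $A_2=F_*A_1$ for a quasiconformal map $F$, which we extend by the identity outside $\mathbb D$. The map $F$ is conformal near each of its fixed points in $\Omega_e$. So the interior of its fixed set is relatively closed in $\Omega_e$, and hence $F$ is the identity on $\Omega_e$.

Let $h_j$ solve $(L_j+1)h_j=0$ in $\mathbb D$, with boundary value $1$. By the maximum principle and Harnack's inequality, $0<c\le h_j\le1$. Let $\Lambda$ be the common DN map of the operators $L_j+1$. For $u\in H^1\cap L^\infty(\mathbb D)$,
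$$\int_{\mathbb D}\Big(A_j\nabla(h_ju)\cdot\nabla(h_ju)+(h_ju)^2\Big)=\int_{\mathbb D}h_j^2A_j\nabla u\cdot\nabla u+\langle\Lambda1,u^2\rangle .$$
Minimize over $u$ with a given smooth trace; the minimizers on both sides are bounded. It follows that $h_1^2A_1$ and $h_2^2A_2$ have the same zero-frequency DN map.

By [ALP] again, $h_2^2A_2=\widetilde F_*(h_1^2A_1)$ for a quasiconformal map $\widetilde F$ equal to the identity outside $\mathbb D$. The map $F^{-1}\circ\widetilde F$ preserves the conformal structure of $A_1$. In isothermal coordinates it is therefore conformal. Since it is the identity on an open set, $\widetilde F=F$. Consequently $h_1=h_2\circ F$.

For $\varphi\in C_c^\infty(\mathbb D)$, the equations for $h_1$ and $h_2$ now give
$$\int h_1\,(\varphi\circ F)=-\int A_1\nabla h_1\cdot\nabla(\varphi\circ F)=-\int A_2\nabla h_2\cdot\nabla\varphi=\int h_1\,(\varphi\circ F)\det DF.$$
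So $\det DF=1$ almost everywhere. A quasiconformal map with unit Jacobian is bi-Lipschitz.

**Step 3: recovering $q$.** Composition with $F$ is unitary and preserves the exterior data. We may therefore assume $L_1=L_2=L$.

We first prove a unique continuation property. Suppose $\psi\in\widetilde H^s(\Omega)$ and $L^s\psi=0$ in a nonempty open set $W\subset\Omega_e$. Apply Lemma 12 to the pair $(\psi,0)$. It shows that each $(L+\lambda)^{-1}\psi$, $\lambda>0$, vanishes in $W$, and hence in $\Omega_e$ by analyticity.

The closed span of these functions is invariant under $(L+1)^{-1}$ and consists of functions supported in $\overline\Omega$. By Rellich's theorem, $(L+1)^{-1}$ is compact on this space. If $\psi\ne0$, the space contains a compactly supported eigenfunction of $L$, contradicting [Al]. Thus $\psi=0$.

We finish as in [GSU, GLX]. Apply (6) with an arbitrary element of $L^2(\Omega)$ in place of $w_j$. By the property just proved, the solutions with exterior values in $C_c^\infty(W)$ have restrictions that are dense in $L^2(\Omega)$.

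Equality of the data gives $\int_\Omega(q_1-q_2)u_1u_2=0$ whenever $u_j$ solves the equation with potential $q_j$ and has exterior value in $C_c^\infty(W_j)$. By density, $q_1=q_2$. ∎
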